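\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Hrel}{H_{\mathrm{rel}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
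\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}

\title[Lattice realization of conformal field theories]{A lattice realization of conformal field theories with fusion category symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every unitary two-dimensional conformal field theory, in the sense of Segal's axioms with a conformal boundary condition, is the scaling limit of a translation invariant, reflection positive lattice model with finitely many states per site. A fusion category symmetry of the theory can be kept exactly on the lattice. The transfer matrix acts on an anyon chain and is built from a single positive two-site gate. We prove that its low lying spectrum converges, with multiplicities, to the spectrum of the field theory, and that the infinite volume correlation functions converge for all fields up to any prescribed dimension. This produces symmetric states on anyon chains with a conformal scaling limit. If the symmetry excludes all nontrivial relevant and marginal scalar fields, the conclusions hold for an open set of gates. The proof uses an exact renormalization map which has the field theory as a fixed point.
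\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Conformal field theories are expected to describe lattice systems at their critical points, and fusion category symmetry is one of the few structures that can be matched exactly between the two. On the lattice it is carried by anyon chains and their face models \cite{FTL,AFM}. Evans and Jones \cite{EJ} formulated this symmetry in infinite volume as an inclusion $B\subseteq A$ of quasi-local algebras. They proved that a fusion category with no fiber functor always has symmetric pure states which are gapless in a categorical sense. The motivation for that theorem is the expectation that such states flow to conformal field theories with the same symmetry. Their proof is non-constructive and gives no information about a scaling limit, and they ask for a concrete state from which a field theory can be read off. The same goal is behind the numerical searches for critical models with Haagerup symmetry \cite{VLV,HLO}.

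There are two separate problems here. The first is to find a conformal field theory with a given symmetry (see \cite{GR}). For the Haagerup category there has been decisive recent progress \cite{Hua,DJX,Arh}. The second is to find a lattice model which has that symmetry and which provably converges to the theory. This is a problem even when the symmetry is trivial. The convergence theorems we know of treat particular models, such as the Ising model \cite{CHI}, lattice fermions \cite{OS}, and weak perturbations of these \cite{GGM}. Zini and Wang \cite{ZW} formulated the question for general anyon chains and settled the Ising case.

In this paper we solve the second problem, for transfer matrices. By a \emph{conformal field theory} (CFT) we mean a unitary theory with a unique vacuum and at least one boundary condition which satisfies Segal's axioms \cite{Seg,MS}; see Definition \ref{def:CFT}. We do not assume that it is rational, integrable, or close to a free theory. For a theory with symmetry category $\cC$, the boundary conditions we use form a module category $\cM$, and we write $\cD=\cC^*_{\cM}$ for the dual category (Definition \ref{def:sym}).

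An object $X\in\cD$ determines an anyon chain with $\cC$-symmetry, whose symmetric operators on two neighboring sites are $\End_{\cD}(X\otimes X)$. A positive element $T$ of this algebra defines a model on the square lattice with one copy of $T$ on each face. Its transfer matrix on a ring of $2n$ sites is
$$\bT_n=T_{\mathrm{ev}}^{1/2}\,T_{\mathrm{odd}}\,T_{\mathrm{ev}}^{1/2},\qquad T_{\mathrm{ev}}=\prod_i T_{2i,2i+1},\quad T_{\mathrm{odd}}=\prod_i T_{2i-1,2i}.$$
Correlation functions $\langle\,\cdot\,\rangle_T$ are obtained by replacing $T$ on finitely many faces by other two-site operators.

\begin{thmalpha}[Lattice realization]\label{thm:A}
Consider a $\cC$-symmetric CFT with central charge $c$ and scaling dimensions $0=\Delta_0<\Delta_1\le\Delta_2\le\cdots$, listed with multiplicity. Fix $\Delta_{\max}>0$. There are an object $X\in\cD$ and a positive invertible $T\in\End_{\cD}(X\otimes X)$, invariant under the symmetries of the square, with the following properties.
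\begin{enumerate}
\item If $\lambda_0(n)\ge\lambda_1(n)\ge\cdots$ are the eigenvalues of $\bT_n$, then for every $j$
$$\lim_{n\to\infty}-\frac{n}{2\pi}\log\lambda_j(n)=\Delta_j-\frac{c}{12}.$$
\item Correlation functions have an infinite volume limit. Every field $\phi$ of dimension $\Delta_\phi\le\Delta_{\max}$ has a two-site operator $O_\phi$, symmetric if $\phi$ is, such that for all distinct $z_1,\dots,z_r\in\RR^2$
$$\lim_{a\to0}a^{-\sum_i\Delta_{\phi_i}}\Big\langle\prod_{i=1}^r O_{\phi_i}(\lfloor z_i/a\rfloor)\Big\rangle_T=\Big\langle\prod_{i=1}^r\phi_i(z_i)\Big\rangle_{\mathrm{CFT}}.$$
\end{enumerate}
\end{thmalpha}

Neither $X$ nor $T$ depends on the size of the system or on the mesh $a$. Thus a single finite matrix determines every scaling dimension of the theory.

\subsection{Symmetric states}
Restricting to a time slice gives a statement in the setting of \cite{EJ}. Let $B=A(\cD,X)\subseteq A$ be the inclusion of the fusion spin chain in the anyon chain.

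\begin{thmalpha}\label{thm:B}
For $X$ as in Theorem \ref{thm:A} there is a $\cC$-symmetric state $\omega$ on $A$, invariant under translation by two sites, with the following property. For each symmetric field $\phi$ of dimension at most $\Delta_{\max}$ there is $b_\phi\in B_{[0,1]}$, with translates $b_\phi(l)\in B_{[2l,2l+1]}$, such that for distinct $u_1,\dots,u_r\in\RR$
$$\lim_{a\to0}a^{-\sum_i\Delta_{\phi_i}}\,\omega\Big(\prod_i b_{\phi_i}(\lfloor u_i/a\rfloor)\Big)=\Big\langle\prod_i\phi_i(u_i,-u_i)\Big\rangle_{\mathrm{CFT}}.$$
\end{thmalpha}

\subsection{Criticality protected by symmetry}
In general the gate $T$ has to be tuned. The only couplings we adjust are those of the symmetric scalar fields of dimension at most $2$. It was argued in \cite{FTL} that categorical symmetry can stabilize a critical point by forbidding its relevant perturbations. We obtain a rigorous form of this principle.

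\begin{thmalpha}[Stability]\label{thm:C}
Suppose the only symmetric scalar fields of dimension at most $2$ are the multiples of the identity. Then for a suitable $X$ there is a nonempty open set, in the space of elements of $\End_{\cD}(X\otimes X)$ invariant under the symmetries of the square, every member of which satisfies the conclusions of Theorems \ref{thm:A} and \ref{thm:B} after multiplication by a positive constant.
\end{thmalpha}

\subsection{Remarks}
The model we start from is due to Brehm and Runkel \cite{BR1,BR2}. They puncture the plane with a lattice of small holes, sum over boundary conditions so that topological lines can pass through the holes, and cut the surface into cells. Closely related tensor networks appear in \cite{CCGH}, and Sopenko \cite{Sop} uses lattices of holes to build chiral states in two dimensions. These networks reproduce CFT amplitudes when the radius of the holes tends to zero and the cutoff on the bond spaces tends to infinity. Our contribution is to control the opposite limit, in which both are held fixed and the system becomes large.

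To do this we regard the holes and the cutoff as a dilute gas of defects in the continuum theory, and follow this gas under changes of scale. Polymer activities, and the exponential weight on large polymers, are borrowed from Brydges and Yau \cite{BY,Bry}, whose fixed point is a Gaussian measure. Here no measure is available. Instead, an activity is a vector in the Hilbert space of the boundary of its polymer. The estimate that makes this work is a chessboard bound in the style of \cite{FILS}. Measuring perturbations of an infinite dimensional tensor in the Hilbert--Schmidt norm follows Kennedy and Rychkov \cite{KR}, who treated the high temperature fixed point.

We should be clear about what is not proved. We obtain a transfer matrix and not a finite range Hamiltonian. The gate is a positive operator, but its matrix entries need not be positive, and we have no useful bound on the size of $X$. We do not show that $\omega$ is pure. Finally, Segal's axioms are our hypothesis, and we do not verify them for any particular theory. Applications to the minimal models or to the Haagerup theory depend on that input, as explained in Example \ref{ex:rational}.

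\subsection{Structure of the paper}
Section \ref{sec:defs} contains the definitions. In Section \ref{sec:RG} we prove the chessboard bound and study the renormalization map. The gate is constructed in Section \ref{sec:gate}, and its scaling limit is computed in Section \ref{sec:limit}. No previous knowledge of the renormalization group is needed.

\section{Anyon chains and conformal field theories}\label{sec:defs}

Throughout, $\cC$ is a unitary fusion category, $\cM$ is an indecomposable unitary module category with a module trace, and $\cD=\cC^*_{\cM}$. We write $d_m$ for the trace of the identity of $m\in\Irr(\cM)$. A reader who is not concerned with symmetry can take all three categories to be finite dimensional Hilbert spaces. We also fix the scale factor $L=17$.

\subsection{Face models}
Let $X\in\cD$ be symmetrically self-dual. The Hilbert spaces $X_{mn}=\cM(m,X\triangleright n)$ carry the trace inner product, and $X_{nm}$ is the conjugate of $X_{mn}$. A \emph{tensor with $p$ legs} is an element of
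$$\bigoplus_{m_1,\dots,m_p\in\Irr(\cM)}X_{m_1m_2}\otimes X_{m_2m_3}\otimes\cdots\otimes X_{m_pm_1}.$$
Tensors drawn on a surface are contracted along their legs, and the label $m$ of every enclosed region is summed with weight $d_m$. Each morphism $1\to X^{\otimes p}$ of $\cD$ defines a tensor, and we call these tensors \emph{symmetric}. This is the graph planar algebra embedding \cite{GMP}. In particular, mirror images of symmetric tensors, and contractions of symmetric tensors in a disc, are symmetric. Tensors with four legs are the operators on two sites of the anyon chain, and the symmetric ones form $\End_{\cD}(X\otimes X)$.

A \emph{face} is a closed unit square centered at a point of $\ZZ^2$. Let $G$ be the symmetry group of the face at the origin. It acts on tensors with four legs, with reflections acting antilinearly.

\begin{defn}
A \emph{gate} is a symmetric $G$-invariant tensor $T$ with four legs. For a lattice $\Lambda\subseteq\ZZ^2$, the partition function $Z_T(\Lambda)$ is the contraction of one copy of $T$ for each face of $\RR^2/\Lambda$.
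\end{defn}

Time runs in the direction $(1,1)$, so that a staircase of edges is a copy of the chain. If $T\ge0$ and $\Lambda_{n,n'}$ is generated by $(n,-n)$ and $(n',n')$, then
\begin{equation}\label{eq:trace}
Z_T(\Lambda_{n,n'})=\Tr\bT_n^{\,n'}=\Tr\bT_{n'}^{\,n}.
\end{equation}
Given tensors $O_i$ and distinct $x_i\in\ZZ^2$, replace $T$ by $O_i$ on the face at $x_i$ and divide by $Z_T(\Lambda)$. We write $\langle\prod_iO_i(x_i)\rangle_T$ for the limit of this ratio along $\Lambda=L^l\Lambda_{2,2}$ as $l\to\infty$. When it exists, it is invariant under translations by $\ZZ^2$.

\subsection{Segal's axioms}
A \emph{surface} is a compact oriented smooth Riemannian surface whose boundary is divided into \emph{physical} pieces, labeled by $\Irr(\cM)$, and \emph{cuts}. A cut is either a boundary circle or an arc which meets the physical boundary at right angles at both ends. Cuts are parametrized. A change of parametrization acts on the Hilbert spaces below by a unitary, and we suppress it from the notation.

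\begin{defn}\label{def:CFT}
A \emph{CFT} of central charge $c$ consists of separable Hilbert spaces $H=\overline H$ and $H_{mn}=\overline{H_{nm}}$, together with a vector $Z(\Sigma)$ for every surface $\Sigma$. This vector lies in the Hilbert tensor product of one copy of $H$ for each closed cut and one copy of $H_{mn}$ for each arc with end labels $m,n$. We require the following.
\begin{enumerate}
\item (Locality) $Z$ is invariant under isometries and continuous in smooth families. It takes disjoint unions to tensor products, and the gluing of two surfaces along any set of cuts to contraction.
\item (Unitarity) Reversing the orientation conjugates $Z(\Sigma)$.
\item (Weyl covariance) Multiplying the metric by $e^{2\sigma}$ multiplies $Z(\Sigma)$ by
$$\exp\frac{c}{24\pi}\Big(\int_\Sigma(|\nabla\sigma|^2+2k_\Sigma\,\sigma)+2\int_{\partial\Sigma}k_{\partial\Sigma}\,\sigma\Big),$$
where $k_\Sigma$ and $k_{\partial\Sigma}$ are the Gaussian and geodesic curvatures.
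\item (Vacuum) The cylinder of circumference $2\pi$ and length $s$ acts as $e^{-s(D-c/12)}$, where $D\ge0$ has a one dimensional kernel, spanned by the amplitude $\Omega$ of the unit disc. A disc whose boundary is physical has nonzero amplitude.
\end{enumerate}
\end{defn}

By (1) and (2), if the double $\mathsf D\Sigma$ of $\Sigma$ along its cuts is smooth, then
\begin{equation}\label{eq:double}
\|Z(\Sigma)\|^2=Z(\mathsf D\Sigma).
\end{equation}
By (3), dilating a surface without corners by $\lambda$ multiplies its amplitude by $\lambda^{c\chi(\Sigma)/6}$, and the flat annulus $\rho\le|z|\le\rho'$ acts as $(\rho/\rho')^{D-c/6}$. This operator is Hilbert--Schmidt, so $D$ has discrete spectrum with finite dimensional eigenspaces $H_\Delta$. The eigenvalues are the scaling dimensions.

A \emph{field} is a finite sum of eigenvectors of $D$. To insert $\phi$ at a point $z$ of a flat region, remove a small disc of radius $\rho$ about $z$ and contract with $\rho^{c/6-D}\phi$. The result $Z(\Sigma;\phi(z))$ does not depend on $\rho$. Inserting $\Omega$ has no effect, and we also denote this field by $1$. The correlation function $\langle\prod_i\phi_i(z_i)\rangle_{\mathrm{CFT}}$ is the component along $\Omega$ of the amplitude of a large disc with these insertions, divided by that of the empty disc. The group $G$ acts on fields, and we call a field \emph{scalar} if it is invariant under the quarter turn.

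\subsection{Categorical symmetry}
Following the point of view of \cite{EJ}, we describe a symmetry by saying which operators are symmetric.

\begin{defn}\label{def:sym}
A CFT is \emph{$\cC$-symmetric} if there are symmetrically self-dual objects $X^1,X^2,\dots$ of $\cD$ and identifications $H_{mn}=\bigoplus_eX^e_{mn}$, compatible with conjugation, for which the amplitude of every polygon is a symmetric tensor. Here a \emph{polygon} is a disc whose boundary alternates between physical arcs and cuts, and a tensor is symmetric if all of its truncations to finitely many $X^e$ are.

A vector $\psi\in H$ is \emph{symmetric} if removing any disc from the interior of any polygon, and contracting with $\psi$, gives a symmetric tensor. These vectors form a closed subspace $H^s$. We let $\Hrel$ be the finite dimensional real space of $G$-invariant symmetric fields of dimension at most $2$.
\end{defn}

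The physical meaning is that topological lines act on boundary conditions, and that this action commutes with the amplitudes of polygons. For trivial $\cC$ the condition is vacuous.

\begin{ex}\label{ex:rational}\textbf{Rational theories.}
The intended examples are the diagonal theories of unitary strongly rational vertex operator algebras $V$. Here $\cC=\cM=\cD=\Rep(V)$, and $H_{mn}$ is the completion of $\bigoplus_a\operatorname{Hom}(m,a\otimes n)\otimes M_a$, where $M_a$ runs over the irreducible modules. The amplitudes of polygons are conformal blocks, and the symmetric fields are $V\otimes\overline V$. The sewing constraints are solved in \cite{FFRS}, and factorization and convergence of conformal blocks are proved in \cite{DGT,Gui}. We do not carry out the passage from these results to the Hilbert space formulation above, so the rest of this example is conditional on it.

The hypothesis of Theorem \ref{thm:C} holds whenever $V_1=0$, and so for every unitary minimal model. If $V$ is the algebra of \cite{Hua}, then $\cD$ is the center of the Haagerup category $\mathcal H$. This acts on $\mathcal H$ with dual category $\mathcal H\boxtimes\mathcal H^{mp}$. The state $\omega|_B$ of Theorem \ref{thm:B} therefore extends to a Haagerup symmetric state on an anyon chain, whose symmetric observables have a conformal scaling limit with $c=8$.
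\end{ex}

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item Take a disc bounded by a closed cut. Insert symmetric vectors, make holes whose labels are summed with weights $d_m$, and replace some polygons between the holes by symmetric tensors. The resulting vector is symmetric. Moreover $H^s$ contains $\Omega$ and is invariant under $G$ and the spectral projections of $D$.
\item An annulus bounded by two closed cuts acts injectively and with dense range, both on $H$ and on $H^s$.
\item For $z\ne0$ the form $\langle\phi(0)\phi'(z)\rangle_{\mathrm{CFT}}$ is nondegenerate on each $H_\Delta$.
\item Let $\phi\in H_\Delta$. On a circle about $0$ which encloses $p$, the vectors produced by $\phi(p)$ and $\phi(0)$ differ by a vector orthogonal to $H_{\le\Delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Glue the disc into a polygon. The result can be cut along arcs into polygons, each containing at most one inserted vector. Its amplitude is then a contraction of symmetric tensors in a disc, with the holes as enclosed regions. In particular $H^s$ is invariant under $e^{-sD}$, hence under the spectral projections. The other assertions are immediate from the definition.

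(2) Cap off the incoming end with a disc and apply the Riemann mapping theorem. This shows that the annulus, precomposed with a second annulus, is conformally round. So the composite is a nonzero multiple of $e^{-sD}$ up to reparametrization, and has dense range on $H$ and on $H^s$. The adjoint is the amplitude of the mirror annulus, which gives injectivity.

(3) Let $\phi'$ be the mirror image of $\phi\neq0$ in the perpendicular bisector of $0$ and $z$. On the Riemann sphere the two point function is a positive multiple of the squared norm of the vector that $\phi$ produces on this circle. It is nonzero by (2).

(4) Replacing $p$ by $\lambda p$ multiplies the component in $H_{\Delta'}$ by $\lambda^{\Delta'-\Delta}$. Now use continuity at $\lambda=0$.
\end{proof}

\section{A renormalization map}\label{sec:RG}

We work on the plane, or on a torus $\RR^2/\Lambda$ with $\Lambda\subseteq(2\ZZ)^2$. A \emph{polymer} $Y$ is a finite union of faces, and $|Y|$ is their number. Faces are closed, so two faces sharing only a corner belong to the same connected component. Let $Y^+$ be the set of points at $\ell^\infty$-distance at most $1/4$ from $Y$, with each corner rounded off smoothly, in a fixed mirror symmetric way, within distance $1/(10L)$. Then $Y^+$ is a surface bounded by closed cuts, and its components correspond to those of $Y$.

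Since $L$ is odd, the dilation $LU$ of a polymer $U$ is a polymer. The curves $\partial Y^+$ and $L\partial U^+$ cross the grid lines (the lines containing the edges of the faces) at right angles, away from the rounded corners.

\subsection{An area bound}
The \emph{insertion points} of the face at $x$ are its center $x$ and the four \emph{side points} $x+(\pm\frac14,0)$, $x+(0,\pm\frac14)$. Let $0<\delta<1/20$. Call a compact flat region $\Sigma$ \emph{tiled} if its boundary is made up of
\begin{itemize}
\item closed cuts along components of curves $\partial Y^+$ or $L\partial U^+$,
\item closed cuts along circles of radius $1/10$ about insertion points or corners of faces,
\item physical pieces on circles of radius $\delta$ about corners of faces, and cuts along the edges joining two such circles.
\end{itemize}

\begin{lem}\label{lem:area}
There are constants $C$, independent of $\delta$, and $C_\delta$ with the following property. If a tiled region $\Sigma$ meets $u$ faces, and its physical boundary meets $v$ faces, then $\|Z(\Sigma)\|\le C^uC_\delta^v$.
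\end{lem}

\begin{proof}
First change the metric conformally so that the double is smooth. Near a circular cut, use a fixed rotationally symmetric metric which is cylindrical at the cut. Near a rounded corner, use a fixed smooth conformal metric on the Schottky double which is invariant under the reflection and is the flat metric away from the corner. Straight cuts need no change. There are boundedly many changes per face and they are of finitely many types. By Weyl covariance they alter the norm by a factor at most exponential in $u$. By \eqref{eq:double} it remains to bound $Z(\mathsf D\Sigma)$.

The double folds onto $\Sigma$. Cut it along the preimage of the vertical grid lines, leaving out the seams along which it was doubled. Each new cut has an even column on one side and an odd column on the other. So $Z(\mathsf D\Sigma)$ is the pairing of the tensor product of the even columns with that of the odd columns. Writing $\Sigma_i$ for the columns, the Cauchy--Schwarz inequality gives
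$$Z(\mathsf D\Sigma)\le\prod_i\|Z(\Sigma_i)\|=\prod_iZ(\mathsf D\Sigma_i)^{1/2}.$$
The doubles $\mathsf D\Sigma_i$ are smooth because the metric and the physical boundary are mirror symmetric near each cut.

Now cut $\mathsf D\Sigma_i$ in the same way along the horizontal grid lines, into pieces $\Sigma_{ij}$, one for each face. Pairing even rows with odd rows gives $Z(\mathsf D\Sigma_i)\le\prod_j\|Z(\Sigma_{ij})\|$. The surface $\Sigma_{ij}$ is determined by the part of $\Sigma$ in a single face, together with its labels and boundary data. There are finitely many possibilities, and those without physical boundary do not depend on $\delta$. Each has finite norm.
\end{proof}

\subsection{Polymer activities}
Let $\cO(Y)$ be the Hilbert space attached to $\partial Y^+$, in which $Z(Y^+)$ lies. We think of its elements as observables supported in $Y$.

\begin{defn}
An \emph{activity} $K$ assigns a vector $K(Y)\in\cO(Y)$ to each nonempty connected polymer. For an arbitrary polymer, $K(Y)$ is the tensor product over the components. On a torus $\mathbb T$ the \emph{partition function} of $K$ is
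$$\mathcal Z(K)=\sum_{Y}Z(\mathbb T\setminus Y^+)\cdot K(Y),$$
where the dot denotes contraction and the empty polymer contributes $Z(\mathbb T)$.
\end{defn}

For $Y\subseteq LU$ define
$$\mu_{U,Y}:\cO(Y)\to\cO(U),\qquad \mu_{U,Y}(v)=L^{-c\chi(U^+)/6}\,Z(LU^+\setminus Y^+)\cdot v.$$
This is a Hilbert--Schmidt operator. It enlarges the support of an observable and then shrinks the plane by the factor $L$. For example,
\begin{equation}\label{eq:scalefield}
\mu_{U,Y}\,Z(Y^+;\phi(z))=Z\big(U^+;(L^{-D}\phi)(z/L)\big).
\end{equation}
By Lemma \ref{lem:area} there is $C_1\ge1$ with $\|\mu_{U,Y}\|\le C_1^{|U|}$ for all $U$ and $Y$.

Let $\overline Y$ be the smallest polymer $U$ with $Y\subseteq LU$.

\begin{defn}
The \emph{renormalization map} is
$$\cR(K)(U)=\sum_{Y:\ \overline Y=U}\mu_{U,Y}K(Y).$$
\end{defn}

The right side factorizes over the components of $U$, so the formula holds for disconnected $U$ as well. If $K$ lives on $\RR^2/L\Lambda$, then $\cR(K)$ lives on $\RR^2/\Lambda$. Gluing, together with the additivity of the Euler characteristic, gives
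\begin{equation}\label{eq:invariance}
\mathcal Z(\cR(K))=\mathcal Z(K).
\end{equation}
The unperturbed CFT is the fixed point $K=0$. Set
$$\Gamma=2^{L^2+1}C_1,\qquad\|K\|=\sup_{Y\text{ connected}}\Gamma^{|Y|}\|K(Y)\|.$$

\begin{prop}\label{prop:analytic}
Let $\cR_n$ be the part of $\cR$ in which $Y$ has $n$ components. For connected $U$,
$$\Gamma^{|U|}\|\cR_n(K)(U)\|\le2^{-|U|}(\Gamma^8\|K\|)^n.$$
The same estimate holds, with the product of the norms, if the components carry different activities.
\end{prop}

\begin{proof}
A walk around a spanning tree of a connected polymer $Y$ lists its faces in a sequence of length less than $2|Y|$, with consecutive faces touching. Any $L$ consecutive terms lie in at most four dilated faces. Hence $|\overline Y|\le4(2|Y|/L+1)$. For $n$ components we get
\begin{equation}\label{eq:geom}
|\overline Y|\le\tfrac12|Y|+4n.
\end{equation}
There are at most $2^{L^2|U|}$ polymers in $LU$. So the left side in the statement is at most $\Gamma^{|U|}\,2^{L^2|U|}\,C_1^{|U|}\,\Gamma^{8n-2|U|}\|K\|^n$, which equals the right side.
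\end{proof}

\subsection{The linearization}
For a connected polymer in the plane, call $v\in\cO(Y)$ \emph{symmetric} if contracting all inner boundary circles with symmetric vectors always gives a symmetric vector on the outer circle. Let $\cK$ be the real Banach space of activities on the plane which take symmetric values, are invariant under $\ZZ^2\rtimes G$, and satisfy $\Gamma^{|Y|}\|K(Y)\|\to0$ as $|Y|\to\infty$.

By Lemma \ref{lem:basic}(1) and Proposition \ref{prop:analytic}, $\cR$ maps a ball about $0$ in $\cK$ into $\cK$. Write $\cR=\cL+\cQ$ with $\cL=\cR_1$. Then $\cQ(0)=0$, and near $0$
\begin{equation}\label{eq:quadratic}
\|\cQ(K)-\cQ(K')\|\le C\max(\|K\|,\|K'\|)\,\|K-K'\|.
\end{equation}

The operator $\cL$ is compact. Indeed, up to translation there are finitely many $U$ with $|U|\le r$, each $\cL(K)(U)$ is a finite sum of Hilbert--Schmidt images of values of $K$, and the remaining $U$ contribute at most $2^{-r}\Gamma^8$ to the operator norm.

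Choose $0<\theta<1$ such that $\theta>L^{2-\Delta}$ for every scaling dimension $\Delta>2$, and such that $\cL$ has no spectrum on the circle of radius $\theta$. Let $\Pi$ be the spectral projection of $\cL$ for the exterior of this circle. It has finite rank, and our next task is to identify its range.

Call a polymer \emph{small} if it lies in a $2\times2$ square of faces. Then $Y^+$ is a disc. Let $Y$ be small and contain the face at the origin, let $q$ be an insertion point of that face, and let $\phi$ be a symmetric field. Define $e(Y,\phi,q)\in\cK$ to be the sum of all images under $\ZZ^2\rtimes G$ of the activity which equals $Z(Y^+;\phi(q))$ on $Y$ and vanishes elsewhere.

\begin{prop}\label{prop:directions}
The range of $\Pi$ has a basis $\Pi e_1,\dots,\Pi e_d$, where $e_i=e(Y_i,\phi_i,q_i)$, the field $\phi_i$ has dimension at most $2$, and either
\begin{enumerate}
\item $q_i=(\frac14,0)$ and $\phi_i$ is scalar, or
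\item $q_i=0$ and the four rotations of $\phi_i$ sum to zero.
\end{enumerate}
\end{prop}

\begin{proof}
Activities supported on polymers of bounded size are dense, so the images of finitely many of them span the range of $\Pi$. After applying a large power of $\cL$, these are supported on small polymers. Since $\cL$ is invertible on the range of $\Pi$, their images still span. By Lemma \ref{lem:basic}(2), the vectors $Z(Y^+;\phi(0))$ with $\phi$ a symmetric field are dense in the symmetric part of $\cO(Y)$ for small $Y$. Therefore the $\Pi e(Y,\phi,0)$ span.

Let $\phi\in H_\Delta$. By \eqref{eq:scalefield}, $\cL^je(Y,\phi,0)$ is supported on small polymers $U$. Each of its values is a sum of $O(L^{2j})$ insertions of images of $L^{-j\Delta}\phi$ at points of $U$. The norm of an insertion is bounded as the point ranges over the compact set $U$. Thus $\|\cL^je(Y,\phi,0)\|=O(L^{j(2-\Delta)})$, which forces $\Pi e(Y,\phi,0)=0$ when $\Delta>2$.

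For $\Delta\le2$, split $\phi$ into its average over the four rotations and a remainder, which is of type (2). By Lemma \ref{lem:basic}(4), moving the average from $0$ to $(\frac14,0)$ changes the activity by an element of the closed span of the $e(Y,\phi',0)$ with $\phi'$ of larger dimension. Descending induction on $\Delta$ completes the proof.
\end{proof}

\begin{lem}\label{lem:stable}
There is a continuous map $\Phi$ from a neighborhood of $0$ in $\ker\Pi$ to the range of $\Pi$, with $\|\Phi(v)\|\le C\|v\|^2$, such that $\|\cR^j(v+\Phi(v))\|\le C\theta^j\|v\|$ for all $j\ge0$.
\end{lem}

\begin{proof}
This is the usual stable manifold argument. Consider the equations
$$K_j=\cL^jv+\sum_{i<j}\cL^{j-i-1}(1-\Pi)\cQ(K_i)-\sum_{i\ge j}\cL^{j-i-1}\Pi\cQ(K_i),\qquad j\ge0,$$
with the norm $\sup_j\theta^{-j}\|K_j\|$. By \eqref{eq:quadratic} and the gap in the spectrum at radius $\theta$, for small $v$ the right side is a contraction of a ball of radius $C\|v\|$. Its fixed point depends continuously on $v$ and satisfies $K_{j+1}=\cR(K_j)$. Put $\Phi(v)=\Pi K_0$.
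\end{proof}

\section{Construction of the critical gate}\label{sec:gate}

Let $F$ be the polygon obtained from a face by removing a quarter disc of radius $\delta$ at each corner. The circular arcs are physical, and the four straight sides are cuts, parametrized $G$-invariantly. For $\xi\in\Hrel$ let $W(\xi)$ be the amplitude of $F$ with $\xi$ inserted at each of the four side points. This is a symmetric $G$-invariant tensor with infinite dimensional legs. It is positive as an operator on two sites, because a diagonal cuts $F$ and its insertions into two halves which are mirror images.

Gluing copies of $F$ produces a surface with a hole at each corner. After summing its label with weights $d_m$, a hole produces the vector $(20\delta)^{D-c/6}b$ on the circle of radius $1/10$ around it. Here $b$ is the vector it produces on the circle of radius $2\delta$, which does not depend on $\delta$. The inner product of $b$ with $\Omega$ is a positive combination of amplitudes of discs with physical boundary. These are positive by \eqref{eq:double} and the vacuum axiom. So the vector of a hole is
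\begin{equation}\label{eq:hole}
\kappa\,(10^{-c/6}\Omega+h),\qquad \kappa=\kappa(\delta)>0,\qquad \|h\|\to0\ \text{ as }\delta\to0.
\end{equation}
The first term in the parentheses is the amplitude of the flat disc of radius $1/10$.

From now on $\varepsilon$ is a small parameter. Unless stated otherwise, constants depend only on the CFT and on $\Delta_{\max}$.

\begin{prop}\label{prop:tune}
For every sufficiently small $\varepsilon>0$ there are $\delta,\eta>0$ with the following property. Let $\xi\mapsto R(\xi)$ be a continuous map from the unit ball about $1$ in $\Hrel$ to the symmetric $G$-invariant four-legged tensors of norm at most $\eta$. Then there is $\xi=1+O(\varepsilon)$ such that the tensor
$$T=\kappa^{-1}\big(W(\xi)+R(\xi)\big)$$
satisfies $Z_T(\Lambda)=\mathcal Z(K_0^\Lambda)$ for all $\Lambda\subseteq(2\ZZ)^2$, with $\|K_0^\Lambda\|\le C\varepsilon$. The activities $K^\Lambda_0$ are given by a local rule, and the activity $K_0\in\cK$ given by the same rule on the plane satisfies
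\begin{equation}\label{eq:decay}
\|K_j\|\le C\varepsilon\theta^j,\qquad K_j:=\cR^j(K_0).
\end{equation}
\end{prop}

\begin{proof}
\emph{The parameters.} Let $t\in\RR^d$ be small. For each $e_i$ from Proposition \ref{prop:directions} and each $g\in\ZZ^2\rtimes G$, introduce a \emph{field defect}: the insertion of $t_i\,g\phi_i$ at the point $gq_i$. We declare its support to be $gY_i$. The field defects at the center of a face sum to zero. Those at a side point sum to $\xi(t)-1$, where
$$\xi(t)=1+\sum_{i\text{ of type (1)}}t_i(\phi_i+\overline{\phi_i})\in\Hrel$$
and the bar denotes the mirror image. The tensor $T$ depends on $t$ only through $\xi(t)$. The remaining parameters only affect how we write it as a gas of polymers.

\emph{The expansion.} In $Z_T(\Lambda)$, choose either $W$ or $R$ on each face. Call the second choice a \emph{face defect}, supported on that face. Glue the copies of $W$, and attach one factor $\kappa^{-1}$ to each hole. A hole which is a corner of a face defect is left as it is. At any other hole use \eqref{eq:hole}: either fill in the flat disc, or insert $h$. Call the second choice a \emph{hole defect}, supported on the four adjacent faces. Finally, at each insertion point of each copy of $W$, choose either the field $1$ or one of the field defects located there.

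Let $Y$ be the union of the supports of the chosen defects. Outside $Y^+$ the surface is the flat torus. For connected $Y$, define $K_0(Y)$ to be the sum of the amplitudes of $Y^+$ over all admissible sets of defects whose supports have union $Y$. Two defects can exclude each other only if their supports overlap. So the sum factorizes over components, and $Z_T(\Lambda)=\mathcal Z(K_0^\Lambda)$. On the plane, $K_0$ is invariant under $\ZZ^2\rtimes G$, and it is symmetric by Lemma \ref{lem:basic}(1).

\emph{The estimate.} Each term of $K_0(Y)$ is obtained by contracting the amplitude of a tiled region with the vectors and tensors of its defects. No tensor is contracted with itself, so the norm is at most the product of the norms. Apply Lemma \ref{lem:area}. Physical boundary occurs only at the corners of face defects. We may therefore assign all factors $C_\delta$, $\kappa^{-1}$ and $\sum_md_m$ to the face defects, a bounded number to each. Choose $\delta$ so that $\|h\|\le\varepsilon$. Then choose $\eta$ so that each face defect, with these factors included, contributes at most $\varepsilon$.

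A term with $n$ defects now has norm at most $C^{|Y|}(\varepsilon+|t|)^n$. We have $n\ge|Y|/4$, and there are at most $C^{|Y|}$ terms. It follows that $K_0=K_0(t)$ lies in $\cK$ and is continuous in $t$, and that the terms with $n\ge2$ have total norm $O((\varepsilon+|t|)^2)$. The terms consisting of a single field defect add up to $\sum_it_ie_i$. Hence
$$K_0(t)=\sum_it_ie_i+O(\varepsilon+|t|^2).$$
The same count gives $\|K_0^\Lambda\|\le C(\varepsilon+|t|)$ on every torus.

\emph{The tuning.} In the basis $\Pi e_i$, the equation $\Pi K_0(t)=\Phi((1-\Pi)K_0(t))$ takes the form $t=f(t)$, where $f$ is continuous and $|f(t)|\le C(\varepsilon+|t|^2)$. For small $\varepsilon$, Brouwer's theorem gives a solution with $|t|\le2C\varepsilon$. Now \eqref{eq:decay} follows from Lemma \ref{lem:stable}.
\end{proof}

We can now make the legs finite dimensional. For a field $\psi$, let $W'(\psi)$ be the amplitude of $F$ with $\psi$ inserted at the center and no other insertions. Let $P$ be the projection of all four legs onto $X=X^1\oplus\cdots\oplus X^{e}$. As $e\to\infty$, $P$ tends strongly to the identity, hence uniformly on compact sets. Fix $e$ so large that
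\begin{equation}\label{eq:cutoff}
\|(1-P)W(\xi)\|\le\eta/2,\qquad\|(1-P)W'(\psi)\|\le\eta\|\psi\|
\end{equation}
for all $\xi$ in the unit ball about $1$ and all $\psi\in H_{\le\Delta_{\max}}$. Let $S(\xi)$ be any continuous family of gates on $X$ of norm at most $\eta/2$. Proposition \ref{prop:tune}, applied with $R(\xi)=S(\xi)-(1-P)W(\xi)$, produces a gate
\begin{equation}\label{eq:gate}
T=\kappa^{-1}\big(PW(\xi)+S(\xi)\big)\in\End_{\cD}(X\otimes X).
\end{equation}
We call a gate obtained in this way \emph{critical}.

\section{The scaling limit}\label{sec:limit}

In this section $T$ is a positive critical gate, constructed with $\varepsilon$ sufficiently small.

\subsection{The spectrum}
Call a connected polymer on a torus \emph{planar} if the components of its preimage in the plane are finite. It may then be identified with any one of them. Connected subsets of planar polymers are planar. By induction, $\cR^j(K_0^\Lambda)$ therefore agrees with $K_j$ on planar polymers. A connected polymer which is not planar has at least $s$ faces, where $s$ is the $\ell^\infty$-length of the shortest period of the torus.

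\begin{prop}\label{prop:torus}
For every $\Lambda\subseteq(2\ZZ)^2$ we have $Z_T(L^l\Lambda)=Z(\RR^2/\Lambda)+O(\theta^l)$ as $l\to\infty$.
\end{prop}

\begin{proof}
Let $K_j'$ be the activity after $j$ steps, on $\RR^2/L^{l-j}\Lambda$. By Proposition \ref{prop:analytic}, the norm of $K'_{j+1}$ on polymers which are not planar is at most $2^{1-s}\Gamma^8\|K'_j\|$, where $s\ge L^{l-j-1}$. This is at most $\theta\|K_j'\|$ provided $j<l-l_0$, for a constant $l_0$. On planar polymers we have \eqref{eq:decay}. By induction, $\|K_j'\|\le C\varepsilon\theta^j$ for $j\le l-l_0$. By \eqref{eq:invariance}, $Z_T(L^l\Lambda)=\mathcal Z(K'_{l-l_0})$. This is a finite sum on a fixed torus. The empty polymer contributes $Z(\RR^2/\Lambda)$, and every other term is $O(\theta^l)$.
\end{proof}

Positivity allows us to pass from these special sizes to all sizes.

\begin{thm}\label{thm:spectrum}
The gate $T$ satisfies part (1) of Theorem \ref{thm:A}.
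\end{thm}

\begin{proof}
For positive $u,v\in L^{-l}\ZZ$ set $f_l(u,v)=\log Z_T(\Lambda_{uL^l,vL^l})$. By \eqref{eq:trace} and H\"older's inequality, $f_l$ is convex in each variable separately. By Proposition \ref{prop:torus}, for positive $u,v$ in the dense set $2\ZZ[1/L]$ it converges to
$$f(u,v)=\log\Tr e^{-2\pi(v/u)(D-c/12)}.$$
Convex functions of one variable which converge on a dense set converge locally uniformly. Apply this first in $u$, with $v\in2\ZZ[1/L]$ fixed, and then in $v$. We find that $f_l(u_l,v_l)\to f(u,v)$ whenever $(u_l,v_l)\to(u,v)\in(0,\infty)^2$.

Every sequence $n\to\infty$ has a subsequence of the form $u_lL^l$ with $u_l$ convergent in $[1,L]$. Using convexity once more to allow real exponents, we conclude that
$$\Tr\bT_n^{\,\beta n}\longrightarrow\Tr e^{-2\pi\beta(D-c/12)}\qquad\text{for all }\beta>0.$$
In particular the numbers $-\frac n{2\pi}\log\lambda_j(n)$ are uniformly bounded below. By the continuity theorem for Laplace transforms, their counting measures converge vaguely to that of the numbers $\Delta_j-c/12$. This is the assertion.
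\end{proof}

\subsection{Marked polymers}
Let $x_1,\dots,x_r\in\ZZ^2$ be distinct, and consider tensors
$$O_i=\kappa^{-1}\big(W'(\psi_i)+R_i\big),$$
where $\psi_i$ is a field and $R_i$ is any tensor. Every two-site operator has this form, with $\psi_i=0$. Replace $T$ by $T+s_iO_i$ on the face at $x_i$, where the $s_i$ are commuting variables with $s_i^2=0$. We want the coefficient of $s_1\cdots s_r$ in the partition function.

For a point $z$ not on a grid line, let $N(z)$ be the $3\times3$ square of faces centered on the face containing $z$. Since $L$ is odd, none of the points $L^{-j}x_i$ lies on a grid line. Repeat the expansion of Proposition \ref{prop:tune}, treating each of the two summands of $s_iO_i$ as a defect with support $N(x_i)$. This gives an activity $\sum_Is_IK_0^I$, where $I\subseteq\{1,\dots,r\}$, $s_I=\prod_{i\in I}s_i$ and $K_0^\varnothing=K_0$. The same estimate bounds $\|K_0^I\|$ in terms of the $O_i$, uniformly in the positions.

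We modify the renormalization step slightly. A term on $Y$ with coefficient $s_I$, whose marks are currently at the points $z_i$, is sent by $\mu_{U,Y}$ to
$$U=\overline Y\cup\bigcup_{i\in I}N(z_i/L).$$
Factorization over components and the identity \eqref{eq:invariance} are unaffected. We obtain activities $K_j^I$ with $K^\varnothing_j=K_j$. Inequality \eqref{eq:geom} gains an additive term $9|I|$. So the proof of Proposition \ref{prop:analytic} gives, for $I\ne\varnothing$ and with $C$ depending on $r$,
\begin{equation}\label{eq:marked}
\Gamma^{|U|}\|K^I_{j+1}(U)\|\le C\,2^{-|U|}\sum_{I=I_1\sqcup\dots\sqcup I_p}\ \prod_{q=1}^p\|K_j^{I_q}\|.
\end{equation}

For a single mark the flow is linear. Let $\cK_z$ be the space of activities of finite norm supported on polymers containing $N(z)$. Then $y_j=K_j^{\{i\}}\in\cK_{L^{-j}x_i}$ satisfies
\begin{equation}\label{eq:linear}
y_{j+1}=(M+Q_j)y_j,\qquad\|Q_j\|\le C\varepsilon\theta^j.
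\end{equation}
Here $M:\cK_z\to\cK_{z/L}$ collects the terms with no unmarked component. We suppress its dependence on $z$, and write $M^j$ for the composite of $j$ consecutive steps. For a field $\phi$, let $\iota\phi\in\cK_z$ be the activity equal to $Z(N(z)^+;\phi(z))$ on $N(z)$ and zero elsewhere. By \eqref{eq:scalefield}, $M\iota=\iota L^{-D}$.

\begin{lem}\label{lem:moments}
Let $\Delta$ be a scaling dimension, and let $\Delta'>\Delta$ be at most the next one. There are maps $\pi:\cK_z\to H_{\le\Delta}$, bounded uniformly in $z$, such that
$$\pi\iota=1\ \text{ on }H_{\le\Delta},\qquad\pi M=L^{-D}\pi,\qquad\|M^j(1-\iota\pi)\|\le CL^{-j\Delta'}.$$
\end{lem}

\begin{proof}
Let $y$ have norm one and be supported on a single polymer with $p$ faces. Its image is supported on a polymer $U$ with $|U|\le p/2+13$, so
$$\|My\|\le(\Gamma C_1)^{p/2+13}\,\Gamma^{-p}\le C\,2^{-100p}.$$
After $\lceil\log_Lp\rceil$ steps the support is the $3\times3$ square around the mark. Put $j_0=\lceil\log_Lp\rceil+1$. Then $M^{j_0}y$ is given by a vector $v\in H$ placed on the unit circle about the mark. The two annuli involved in this last step have uniformly bounded amplitudes, by continuity. Each step increases the norm by a bounded factor. So $v$, and all $M^jy$ with $1\le j\le j_0$, have norm at most $Cp^C2^{-100p}$.

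For $j\ge j_0$, $M^jy$ is given in the same way by $L^{-(j-j_0)D}v$. Define $\pi y=L^{j_0D}v_{\le\Delta}$, where $v_{\le\Delta}$ is the component of $v$ in $H_{\le\Delta}$. This does not change if $j_0$ is increased, which proves the two identities. For all $j\ge1$, both $\|\pi y\|$ and $L^{j\Delta'}\|M^j(1-\iota\pi)y\|$ are at most $Cp^C2^{-100p}$. At most $2^{6p}$ connected polymers with $p$ faces contain a given face. So we may sum over polymers, and the lemma follows.
\end{proof}

We write $\pi_0$ for the map $\pi$ with $\Delta=0$, regarded as a linear functional.

\begin{prop}\label{prop:infinite}
The limit $\langle\prod_iO_i(x_i)\rangle_T$ exists. If $I=\{1,\dots,r\}$ and all the points $L^{-j}x_i$ lie in the face at the origin, then
$$\Big|\Big\langle\prod_iO_i(x_i)\Big\rangle_T-\pi_0K_j^I\Big|\le C\theta^j\|K_j^I\|.$$
\end{prop}

\begin{proof}
From step $j$ on, every marked polymer contains $N(0)$, so two of them cannot occur together. Hence $K^I$ obeys \eqref{eq:linear} with a single mark at $0$. By Lemma \ref{lem:moments} the powers of $M$ converge to $\iota\pi_0$, and the norms of the $Q_i$ are summable. Therefore $K_i^I\to\alpha\,\iota1$ as $i\to\infty$, for a number $\alpha$ with $|\alpha-\pi_0K_j^I|\le C\theta^j\|K_j^I\|$.

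It remains to identify $\alpha$ with the limit over the tori $\RR^2/L^l\Lambda_{2,2}$. The activities on the torus agree with those on the plane on planar polymers. On the other polymers, \eqref{eq:marked} has the prefactor $C2^{-s}$. By induction on the number of marks, as in Proposition \ref{prop:torus}, the marked activities are bounded uniformly in $l$ up to step $l-l_0$, for a suitable $l_0$. So for fixed $w\ge l_0$, at step $l-w$ the fully marked activity is $\alpha\,\iota1+O(2^{-L^w})+o(1)$ and the unmarked one is $o(1)$, as $l\to\infty$. The last $w$ steps multiply the errors by at most $C^w$. The coefficient of $s_I$ in the partition function is thus
$$\alpha\,Z(\RR^2/\Lambda_{2,2})+O(C^w2^{-L^w})+o(1).$$
Let $l\to\infty$ and then $w\to\infty$, and divide by the partition function using Proposition \ref{prop:torus}.
\end{proof}

\subsection{Correlation functions}
For $\psi\in H_{\le\Delta_{\max}}$ put $O[\psi]=\kappa^{-1}PW'(\psi)$. This is a two-site operator, and it is symmetric if $\psi$ is. Under renormalization it mixes with fields of lower dimension, which have to be subtracted.

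\begin{lem}\label{lem:represent}
There is $\gamma<1$, and for each $x\in\ZZ^2$ there is a linear map $\Psi_x=1+O(\varepsilon)$ of $H_{\le\Delta_{\max}}$ which preserves each $H_{\le\Delta}$ and the symmetric fields, with the following property. For $\phi\in H_\Delta$, the activities $y_j$ of the single mark $O[\Psi_x\phi]$ at $x$ satisfy
\begin{equation}\label{eq:represent}
\|L^{j\Delta}y_j-\iota\phi\|\le C\gamma^j\|\phi\|.
\end{equation}
The bounds are uniform in $x$.
\end{lem}

\begin{proof}
Let $J\psi\in\cK_x$ be the initial marked activity of $O[\psi]$, for $\psi\in H_{\le\Delta}$. The term with $\psi$ inserted and no other defect is $\iota\psi$. By \eqref{eq:cutoff} and the estimate in Proposition \ref{prop:tune}, the other terms are $O(\varepsilon\|\psi\|)$. Thus $\pi J=1+O(\varepsilon)$ is invertible and $(1-\iota\pi)J=O(\varepsilon)$.

Write $y_j=\iota u_j+v_j$ with $u_j\in H_{\le\Delta}$ and $v_j\in\ker\pi$, and consider the equations
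\begin{align*}
u_j&=L^{-j\Delta}\phi-\sum_{i\ge j}L^{(i+1-j)D}\pi Q_iy_i,\\
v_j&=M^j(1-\iota\pi)J(\pi J)^{-1}u_0+\sum_{i<j}M^{j-i-1}(1-\iota\pi)Q_iy_i.
\end{align*}
Use the norm $\sup_jL^{j\Delta}\|y_j\|$. By \eqref{eq:linear} and Lemma \ref{lem:moments}, the part of the right side which is linear in $y$ has norm $O(\varepsilon)$. So there is a unique solution, and it is linear in $\phi$. It satisfies \eqref{eq:linear}, with $y_0=J\Psi_x\phi$ for $\Psi_x\phi:=(\pi J)^{-1}u_0$. Substituting the solution back into the equations gives \eqref{eq:represent} for any $\gamma>\max(\theta,L^{\Delta-\Delta'})$. All the maps involved preserve symmetric vectors, so $\Psi_x\phi$ is symmetric if $\phi$ is.
\end{proof}

If the same tensor is placed at a point congruent to $x$ modulo $L^l\ZZ^2$, then the first $l$ steps of its flow are translates of those at $x$. So \eqref{eq:represent} still holds for $j\le l$.

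\begin{prop}\label{prop:scaling}
Let $\phi_1,\dots,\phi_r$ be fields of dimensions $\Delta_{\phi_i}\le\Delta_{\max}$. Let $x_i,x_i'\in\ZZ^2$ depend on $l$, with $x_i\equiv x_i'$ modulo $L^l\ZZ^2$, and suppose that $L^{-l}x_i\to z_i$, where the $z_i$ are distinct. Then
$$L^{l\sum_i\Delta_{\phi_i}}\Big\langle\prod_iO[\Psi_{x_i'}\phi_i](x_i)\Big\rangle_T\longrightarrow\Big\langle\prod_i\phi_i(z_i)\Big\rangle_{\mathrm{CFT}}.$$
\end{prop}

\begin{proof}
In this proof constants may depend on $T$, the $\phi_i$ and the $z_i$. Put $y_j^I=L^{j\sum_{i\in I}\Delta_{\phi_i}}K_j^I$. These satisfy \eqref{eq:marked} with a larger constant. For $|I|=1$ they are controlled by \eqref{eq:represent} up to step $l$.

If $|I|\ge2$, a connected polymer containing the marks in $I$ at step $j\le l$ has at least $\nu L^{l-j}$ faces, for some $\nu>0$. The prefactor in \eqref{eq:marked} is therefore at most $1/2$ until step $l-l_0$, for a constant $l_0$. By induction on $|I|$, the $y_j^I$ are bounded uniformly in $l$ and $j\le l-l_0$. One more use of \eqref{eq:marked} gives
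$$\|y^I_{l-w}\|\le C\,2^{-\nu L^w}\qquad(|I|\ge2,\ l_0\le w<l).$$

Fix $w$. Compare the data at step $l-w$ with the \emph{continuum data}, which consist of $\iota\phi_i$ at each mark, with all other activities zero. As $l\to\infty$ the difference is $O(2^{-\nu L^w})+o(1)$. Choose a constant $l_1$ so that all the marks lie in the face at the origin at step $l+l_1$, and apply $w+l_1$ steps to both sets of data. The unmarked activity remains $o(1)$. Each step is linear in $y^I$, with a source term which is multilinear in the activities with fewer marks. So the difference grows by a factor at most $C^{w+l_1}$.

For $I=\{1,\dots,r\}$, the continuum data evolve into the insertion of $\prod_i\phi_i(L^{-l-l_1}x_i)$ in $N(0)^+$. The functional $\pi_0$ sends this to the CFT correlation function. By Proposition \ref{prop:infinite} and the scale covariance of CFT correlation functions, the left side in the statement equals
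$$\Big\langle\prod_i\phi_i(L^{-l}x_i)\Big\rangle_{\mathrm{CFT}}+O(C^w2^{-\nu L^w})+o(1).$$
Let $l\to\infty$ and then $w\to\infty$.
\end{proof}

The maps $\Psi_x$ were defined using the position of $x$ in a hierarchy of blocks. The model itself is translation invariant, and this removes the dependence on $x$.

\begin{lem}\label{lem:independent}
We have $\Psi_x=\Psi_0$ for all $x\in\ZZ^2$.
\end{lem}

\begin{proof}
Put $O_\phi=O[\Psi_0\phi]$ and $z=(1,0)$. Assume inductively that the claim holds on $H_{<\Delta}$. For $\phi\in H_\Delta$ write $\Psi_0\phi=\Psi_x(g_x\phi+\phi')$, with $g_x\phi\in H_\Delta$ and $\phi'\in H_{<\Delta}$.

Suppose $\phi'\ne0$, and let $\phi''\in H_{\Delta''}$ be its nonzero component of lowest dimension. By Lemma \ref{lem:basic}(3), there is $\psi\in H_{\Delta''}$ with $\langle\phi''(0)\psi(z)\rangle_{\mathrm{CFT}}\ne0$. By Proposition \ref{prop:scaling}, $\langle O_\phi(x)O_\psi(x+L^lz)\rangle_T$ is asymptotic to a nonzero multiple of $L^{-2l\Delta''}$. By translation invariance it equals $\langle O_\phi(0)O_\psi(L^lz)\rangle_T$, which is $O(L^{-l(\Delta+\Delta'')})$. This is a contradiction, so $\phi'=0$.

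For $\phi,\psi\in H_\Delta$ let $\beta(\phi,\psi)=\langle\phi(0)\psi(z)\rangle_{\mathrm{CFT}}$. Then
$$\beta(g_x\phi,g_{x'}\psi)=\lim_{l\to\infty}L^{2l\Delta}\langle O_\phi(x)O_\psi(x'+L^lz)\rangle_T=\beta(\phi,g_{x'-x}\psi).$$
Taking $x'=x$ shows that $g_x$ preserves $\beta$. Since $\beta$ is nondegenerate, it follows that $g_{x'}=g_xg_{x'-x}$. So $x\mapsto g_x$ is a representation of $\ZZ^2$, all of whose values are within $O(\varepsilon)$ of the identity. A matrix whose powers all lie within $1/2$ of the identity is the identity. Hence $g_x=1$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:A}]
In \eqref{eq:gate}, take $S$ to be a small positive multiple of the sum of the identity of $X\otimes X$ and its rotation by a quarter turn. The rotated term is a cap followed by a cup, so it is positive, and the sum is a gate. Since $PW(\xi)\ge0$, the critical gate $T$ is positive and invertible. Part (1) is Theorem \ref{thm:spectrum}, and the infinite volume limit exists by Proposition \ref{prop:infinite}.

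Set $O_\phi=O[\Psi_0\phi]$. Every sequence $a\to0$ has a subsequence along which $aL^l\to\sigma\in[1,L]$ for suitable integers $l\to\infty$. Then $L^{-l}\lfloor z_i/a\rfloor\to z_i/\sigma$. By Proposition \ref{prop:scaling} and Lemma \ref{lem:independent}, the expression in part (2) converges along this subsequence to
$$\sigma^{-\sum_i\Delta_{\phi_i}}\Big\langle\prod_i\phi_i(z_i/\sigma)\Big\rangle_{\mathrm{CFT}}=\Big\langle\prod_i\phi_i(z_i)\Big\rangle_{\mathrm{CFT}}.$$
The limit does not depend on the subsequence, which proves part (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Each local algebra $B_I$ acts on all sufficiently long rings. Let $\omega_B$ be a weak limit point of the states
$$b\longmapsto\Tr(b\,\bT_n^{\,n})/\Tr\bT_n^{\,n},\qquad n=2L^l.$$
This is a state on $B$, invariant under translation by two sites. Put $\omega=\omega_B\circ E$, where $E:A\to B$ is the unique conditional expectation. This state is symmetric \cite[Section 5]{EJ}.

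For a symmetric field $\phi$ let $b_\phi=T^{-1/2}O_\phi T^{-1/2}\in B_{[0,1]}$. Inserting the translate $b_\phi(i)$ in the trace replaces one factor $T$ of $T_{\mathrm{ev}}$ by $O_\phi$, on the face at $(i,-i)$. The assertion now follows from part (2) of Theorem \ref{thm:A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Here $\Hrel=\RR1$, so $\xi=\sigma1$ and $W(\xi)=\sigma^4W(1)$. Let $S_0$ be any sufficiently small gate, and take $S(\xi)=\sigma^4S_0$ in \eqref{eq:gate}. We find that a positive multiple of $PW(1)+S_0$ is critical. The gates of this form which are positive and invertible make up an open set. It is nonempty, by the choice of $S$ in the proof of Theorem \ref{thm:A}. The two preceding proofs apply to each of them.
\end{proof}

\begin{remark}
In the situation of Theorem \ref{thm:C} we may also take $S_0=0$, since invertibility of $T$ was used only to define $b_\phi$. Thus the truncated amplitude $PW(1)$, which is a square lattice version of the model of \cite{BR1}, converges to the CFT as soon as the holes are small enough and the cutoff is then large enough. Only its normalization has to be adjusted.
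\end{remark}

Writing $T=e^{-h}$ exhibits $\bT_n$ as one step of a product formula for the symmetric Hamiltonian $\sum_ih_{i,i+1}$. The step is not small, so nothing follows about that Hamiltonian. This leaves the following problem.

\begin{quest}
Does Theorem \ref{thm:A} hold with $\bT_n=e^{-H_n}$, where $H_n$ is a translation invariant symmetric Hamiltonian of finite range?
\end{quest}

\end{document}
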